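\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Zz{\mathbf{Z}}
\def\Qq{\mathbf{Q}}
\def\Rr{\mathbf{R}}
\def\Hh{\mathbf{H}}
\def\PSL{\mathrm{PSL}_2(\mathbf{C})}
\def\Stab{\operatorname{Stab}}
\def\Int{\operatorname{Int}}
\def\bord{\partial}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\begin{document}
\title{Geometric decompositions for the fundamental groups of open $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the fundamental group of any orientable $3$-manifold is locally a free product of a free group and of certain canonical subgroups. Each of these subgroups is the group of a $3$-manifold with a locally finite splitting, along tori and open annuli, into complete hyperbolic and Seifert pieces. We also characterize algebraically the infinite groups that occur as such subgroups.
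\end{abstract}

\section*{Introduction}

A compact orientable $3$-manifold can be cut along spheres, disks, annuli and tori into hyperbolic and Seifert pieces. This is the work of Kneser, Jaco--Shalen, Johannson, Thurston and Perelman (see~\cite{afw}). Scott's core theorem~\cite{core} turns it into a description of all finitely generated groups of orientable $3$-manifolds.

For open manifolds the cutting process breaks down. Scott~\cite{scott} found one with no prime decomposition, and Maillot~\cite{maillot} found an irreducible one whose canonical tori cannot be made locally finite. Maillot also points out the lack of any proposed description of open $3$-manifolds by geometric ones. His examples defeat the natural candidate, a locally finite splitting along tori and open annuli.

The aim of this paper is to show that this candidate is correct for fundamental groups, once the contribution of spheres and $1$-handles is set aside. We assume no bound on genus or geometry.

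All $3$-manifolds below are orientable. Call a connected $3$-manifold without boundary \emph{geometrizable} if it contains a locally finite family of disjoint $\pi_1$-injective tori and properly embedded open annuli, such that each complementary component is Seifert fibered or has a complete hyperbolic metric. A group is \emph{locally one-ended} if each finite subset lies in a finitely generated one-ended subgroup. A \emph{block} of a group is a subgroup which is maximal among those that are either finite and nontrivial, or locally one-ended. For a compact manifold, the blocks are the conjugates of the Grushko factors other than~$\Zz$.

\begin{main}\label{structure}
Let $G$ be the fundamental group of a connected $3$-manifold.
\begin{enumerate}
\item Every block of $G$ is the fundamental group of a geometrizable manifold.
\item Distinct blocks intersect trivially. Every finite subset of $G$ lies in a subgroup $B_1*\dots*B_k*F$, where the $B_i$ are blocks and $F$ is free of finite rank.
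\end{enumerate}
\end{main}

The nonabelian groups of the pieces do not depend on the choices made in the construction (Proposition~\ref{unique}).

The second theorem says which groups occur as infinite blocks. An \emph{abelian splitting} of a group is an action without inversions on a simplicial tree, with abelian edge stabilizers. A subgroup is \emph{elliptic} if it fixes a vertex. We call a subgroup $A\cong\Zz^2$ of $G$ \emph{canonical} if it lies in a finitely generated subgroup $H$ such that $A$ is elliptic in every abelian splitting of $H$.

\begin{main}\label{charac}
For a countable, locally one-ended group $G$, the following are equivalent.
\begin{itemize}
\item[(1)] $G$ is the fundamental group of a $3$-manifold.
\item[(2)] $G$ is the fundamental group of a geometrizable manifold.
\item[(3)] $G$ has these three properties:
\begin{itemize}
\item[(a)] every finitely generated subgroup is a $3$-manifold group;
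\item[(b)] every abelian subgroup is finitely generated;
\item[(c)] if the normalizer $S$ of an infinite cyclic subgroup is not finitely generated, then the quotient of $S$ by some infinite cyclic normal subgroup is a free product of cyclic groups, in which the image of every canonical subgroup of $G$ contained in $S$ is conjugate into a factor.
\end{itemize}
\end{itemize}
\end{main}

Given (a), conditions (b) and (c) hold as soon as centralizers of nontrivial elements are finitely generated. So for locally one-ended groups with such centralizers, \emph{being a $3$-manifold group is a local property}. The manifolds in (a) are not assumed to embed in one another, nor to be compatible in any way.

Call an irreducible open $3$-manifold \emph{end-irreducible} if it is exhausted by compact connected submanifolds whose boundary components are incompressible and of positive genus.

\begin{maincor}\label{endirr}
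An end-irreducible open $3$-manifold $W$ is homotopy equivalent to a geometrizable manifold. Moreover, $W$ itself splits along a locally finite family of $\pi_1$-injective tori and open annuli into pieces that are homotopy equivalent to complete hyperbolic or Seifert manifolds.
\end{maincor}

The closest earlier results concern the atoroidal case. Souto and Stover~\cite{ss} used Thurston's compactness theorem to obtain a hyperbolic manifold from an exhaustion by acylindrical pieces. Section~\ref{hyp} builds on their idea; see also~\cite{cs}. Cremaschi~\cite{cre1} determined which manifolds are hyperbolic among those exhausted by hyperbolizable pieces with incompressible boundary of bounded genus. He also showed~\cite{cre2} that a locally hyperbolic manifold need not have the homotopy type of a hyperbolic one. The necessity of~(b) goes back to Evans--Moser~\cite{em} and Evans--Jaco~\cite{ej}, and the exhaustion in Section~\ref{open} is that of Brin--Thickstun~\cite{bt}. The main new step is that the characteristic splittings of an arbitrary ascending chain of one-ended $3$-manifold groups have a simplicial limit, whose vertices can be analyzed one at a time.

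Two things are not claimed. We do not assert that the pieces of $W$ in Corollary~\ref{endirr} are homeomorphic to geometric ones. Nor do we classify the ways in which blocks and free groups can be assembled: Section~\ref{examples} shows that the converse of Theorem~\ref{structure} is false.

\section{Compact manifolds}\label{compact}

By~\cite{core} and the prime decomposition, a finitely generated one-ended $3$-manifold group is $\pi_1J$ for some compact aspherical irreducible $J$ with incompressible boundary. Its abelian subgroups are finitely generated. In this section $\bord J\neq\emptyset$.

Cut $J$ along the frontier of its characteristic submanifold~\cite{js,joh}, and let $T_J$ be the dual tree. This is an abelian splitting of $\pi_1J$. The pieces, and the corresponding vertices, are of three types:
\begin{itemize}
\item[(S)] Seifert manifolds whose frontier is a union of fibers, including the products of an annulus or a torus with an interval;
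\item[(I)] $I$-bundles over surfaces of negative Euler characteristic, whose frontier is the vertical boundary;
\item[(R)] the remaining, acylindrical, pieces.
\end{itemize}
We collect the standard facts that we need.

\begin{prop}\label{jsj}
\begin{enumerate}
\item Every subgroup isomorphic to $\Zz^2$ is elliptic in $T_J$.
\item The interior of a piece of type I or R has a complete hyperbolic metric for which the stabilizers of the edges at the corresponding vertex are pairwise distinct maximal parabolic subgroups.
\item At a vertex of type S, the fiber group $\phi$ lies in each edge stabilizer, with torsion-free quotient. The stabilizers of two distinct edges at this vertex meet exactly in $\phi$, unless the vertex has valence two, in which case they are equal.
\item The normalizer of an infinite cyclic subgroup $C$ is either isomorphic to $\Zz$, $\Zz^2$ or the Klein bottle group, or else it is the stabilizer of a vertex of type S whose fiber group contains $C$. In the last case, if $C$ is conjugate into the group of a component of $\bord J$, then the piece meets $\bord J$.
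\item The fixed set in $T_J$ of a nontrivial element has diameter at most a universal constant.
\item The stabilizers of edges, and of vertices of type R, are elliptic in every abelian splitting of $\pi_1J$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertions (i), (iii) and (iv) belong to the theory of the characteristic submanifold~\cite{js,joh}. A piece of type I or R is a pared manifold with respect to its frontier, so (ii) is Thurston's hyperbolization theorem~\cite{morgan}. By (ii), the interior vertices of a segment fixed by a nontrivial element are of type S. Then (v) follows from (iii), because fibrations of neighboring components of the characteristic submanifold do not match.

For (vi), map the universal cover of $J$ equivariantly to the given tree, and make the preimage of the midpoints of edges incompressible. Its components have abelian groups, so the essential ones are annuli and tori. They can be isotoped into the interior of the characteristic submanifold.
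\end{proof}

Let $\Sigma$ be a compact surface with $\chi(\Sigma)<0$. We use two facts about it~\cite[\S5]{gl}. First, a nontrivial minimal abelian splitting of $\pi_1\Sigma$ with elliptic boundary groups is dual to a family of disjoint, nonperipheral, two-sided simple closed curves. Second, unless $\Sigma$ is a pair of pants, every nonperipheral closed curve essentially crosses some two-sided simple closed curve. The second fact also holds for curves of infinite order on a $2$-orbifold with cone points, if its Euler characteristic is negative enough.

The geometric input is the first assertion of Thurston's `broken windows only' theorem. The \emph{window} of a pared manifold $(Q,P)$ is the $I$-bundle part of the characteristic submanifold of $(Q,\bord Q\setminus P)$.

\begin{theo}[{\cite[Theorem 0.1]{thurston}}]\label{windows}
Let $(Q,P)$ be a compact pared $3$-manifold with $\bord Q\setminus P$ incompressible. Consider the discrete faithful representations $\pi_1Q\to\PSL$ for which $P$ is parabolic. Their restrictions to the group of any component of the complement of the window form a bounded set up to conjugacy.
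\end{theo}

\section{The limit tree}\label{tree}

Throughout Sections~\ref{tree} and~\ref{hyp}, the group $G$ is an increasing union of subgroups $G_m=\pi_1J_m$, where each $J_m$ is as in Section~\ref{compact} and is oriented. We write $T_m:=T_{J_m}$.

Observe that for $m\ge n$, \emph{the stabilizers of edges of $T_n$, and of vertices of type R or S, are elliptic in $T_m$}. For edges and for type R this is Proposition~\ref{jsj}(vi). For type S, each element has a power in an edge group or in a subgroup $\Zz^2$, hence is elliptic. A finitely generated group of elliptic elements is elliptic.

\begin{lem}\label{bounded}
There are vertices $x_m\in T_m$ such that $d(x_m,gx_m)$ is bounded as $m\to\infty$, for each $g\in G$.
\end{lem}

\begin{proof}
Say that a sequence of vertices $p_m\in T_m$ is a \emph{center} for a subgroup if $d(p_m,gp_m)$ is bounded for each of its elements $g$. Suppose that $c\neq1$ is elliptic in $T_m$ for all large $m$. A center for $\langle c\rangle$ stays at bounded distance from the fixed set of $c$. So by Proposition~\ref{jsj}(v), any two centers for $\langle c\rangle$ are at bounded distance.

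Fix $n$. We first show that each vertex stabilizer of $T_n$ has a center. This is clear for types R and S. Consider a vertex of type I with base $\Sigma$. The boundary groups of $\Sigma$ are elliptic in $T_m$, so a minimal subtree of $\pi_1\Sigma$ in $T_m$ is dual to a family of curves $\mathcal C_m$, possibly empty. Each curve of $\mathcal C_m$ fixes an edge of $T_m$. It is therefore elliptic in $T_{m'}$ for $m'>m$, and can be made disjoint from $\mathcal C_{m'}$. Hence only finitely many isotopy classes of curves occur in $\bigcup_m\mathcal C_m$. By Proposition~\ref{jsj}(v), the number of parallel copies of a curve is bounded. So there are only finitely many minimal subtrees up to equivariant isomorphism, and $\pi_1\Sigma$ has a center.

Next we show that $G_n$ has a center. We may assume that $T_n$ has an edge. Centers for the stabilizers of equal or adjacent vertices of $T_n$ are at bounded distance, since they are centers for a common edge group. By connectedness this holds for any two vertices. If $(p_m)$ is a center for the stabilizer of $u$ and $g\in G_n$, then $(gp_m)$ is a center for that of $gu$. Thus $(p_m)$ is a center for $G_n$.

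If every $T_n$ is a point there is nothing more to prove. Otherwise take $c\ne1$ in an edge group of some $T_n$, and let $x_m$ be fixed by $c$. Then $(x_m)$ is at bounded distance from a center of $G_k$, for each $k\ge n$.
\end{proof}

Fix a nonprincipal ultrafilter on the set of indices; `almost all' refers to it. The ultralimit of the pointed trees $(T_m,x_m)$ is a simplicial tree, and $G$ acts on it without inversions by Lemma~\ref{bounded}. Fixed sets of nontrivial elements have bounded diameter.

If $G$ has a hyperbolic element, let $T$ be the union of the axes. Otherwise the fixed trees of the $G_n$ are nonempty, nested and bounded. Their points nearest to the base point are then eventually constant, so $G$ fixes a vertex, and we let $T$ be this vertex.

A vertex $v$ or an edge $e$ of $T$ is represented by a sequence $(v_m)$ or $(e_m)$. Its stabilizer $G_v$ or $G_e$ consists of the elements that fix almost all terms. The \emph{type} of $v$ is that of almost all $v_m$. We write $V_m$ for the stabilizer of $v_m$ in $G_m$.

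\begin{prop}\label{limit}
\begin{enumerate}
\item The tree $T$ is countable and has no vertex of valence one. Its edge stabilizers are abelian and nontrivial. Every subgroup $\Zz^2$ is elliptic.
\item If $v$ has type R or S and $G_v$ is nonabelian, then $G_v$ is the increasing union of the groups $V_m$, taken over a set of almost all $m$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Each edge lies on an axis, hence in the minimal subtree of some $G_n$. Its stabilizer is nontrivial because $G_n$ is one-ended. A subgroup $\Zz^2$ fixes a vertex of $T_m$ at bounded distance from $x_m$, hence is elliptic in the limit. The rest is immediate.

(ii) Let $L\subset G_v$ be finitely generated and nonabelian. Consider the indices $m$ for which $v_m$ has the type of $v$ and $L\subset V_m$. Since edge groups are abelian, $v_m$ is the only vertex fixed by $L$. If $m<m'$ are two such indices, then $V_m$ is elliptic in $T_{m'}$, so it fixes $v_{m'}$. Hence $V_m\subset V_{m'}$ and $V_m\subset G_v$. Conversely, each element of $G_v$ lies in almost all $V_m$.
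\end{proof}

Let $e$ be an edge at $v$ with $G_e\cong\Zz^2$. For almost all $m$, the group $G_e$ has finite index in the group of a boundary torus of the piece $v_m$. The boundary orientation then orients $G_e\otimes\Rr$. Let $o(v,e)$ be the orientation obtained for almost all $m$. The two endpoints of $e$ give opposite orientations.

We say that an oriented aspherical $3$-manifold $N_v$ with group $G_v$ \emph{realizes} $v$ if:
\begin{itemize}
\item its boundary components are $\pi_1$-injective tori and open annuli;
\item their lifts to the universal cover are in equivariant bijection with the edges at $v$;
\item the boundary tori carry the orientations $o(v,e)$.
\end{itemize}

\section{Hyperbolic vertices}\label{hyp}

\begin{prop}\label{hyperbolic}
Every vertex $v$ of type I or R is realized by a manifold whose interior has a complete hyperbolic metric.
\end{prop}

\begin{proof}
Let $\rho_m:V_m\to\PSL$ be the holonomy given by Proposition~\ref{jsj}(ii), chosen compatibly with the orientation. That assertion passes to the limit in the following form:
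\begin{itemize}
\item[$(*)$] distinct edges at $v$ have stabilizers which meet trivially, and $G_e$ is the centralizer in $G_v$ of each of its nontrivial elements.
\end{itemize}
In particular $G_v$ is nonabelian if $T$ has an edge. It is also nonabelian if $T$ is a point, for otherwise every $J_m$ would be $T^2\times I$, of type S. We look for a discrete faithful representation $\rho$ of $G_v$ with parabolic edge groups.

Take $n$ so large that $H:=G_n\cap G_v$ is nonabelian. Then $v$ lies in the minimal subtree of $G_n$ in $T$. The quotient of this subtree is a finite graph of groups with finitely generated edge groups, so $H$ is finitely generated. Let $E_1,\dots,E_k$ be the edge groups incident to $H$ in this graph. Any abelian splitting of $H$ in which the $E_i$ are elliptic can be inserted at $v$, and gives an abelian splitting of $G_n$. Since $G_n$ is one-ended, $H$ has no nontrivial free splitting in which the $E_i$ are elliptic. For almost all $m$ we have $H\subset V_m$, and the groups $\rho_m(E_i)$ are parabolic.

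\medskip
\emph{Type I.} Here $V_m=\pi_1\Sigma_m$ for a compact surface $\Sigma_m$. The cover of $\Sigma_m$ with group $H$ is compact, and each of its boundary circles carries some $E_i$, since otherwise an arc would give a free splitting as above. So $[V_m:H]\le|\chi(H)|$. Any finitely generated subgroup of $G_v$ lies in almost all $V_m$. Hence $[G_v:H]$ is finite, and we may increase $n$ so that $H=G_v$. The parabolic elements for $\rho_m|_H$ are the nontrivial elements having a power conjugate into some $E_i$, so they do not depend on $m$. We take $\rho:=\rho_m|_H$ for one such $m$.

\medskip
\emph{Type R.} Take $n$ in the set of indices of Proposition~\ref{limit}(ii), so that $V_n\subset H$. We claim that the representations $\rho_m|_{V_n}$, for almost all $m$, are bounded up to conjugacy.

Apply the relative core theorem~\cite{mcc} to one of the manifolds $\Hh^3/\rho_m(H)$. It gives a pared manifold $(Q,P)$ with group $H$, where $P$ represents the cusps of rank two and the cusps containing the $E_i$. A compressing disk for $\bord Q\setminus P$ would give a forbidden free splitting. So Theorem~\ref{windows} applies to almost all $\rho_m|_H$.

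The frontier of the window, and the vertical annuli over simple closed curves in its base, define abelian splittings of $H$ in which the $E_i$ are elliptic. They extend to $G_n$, so $V_n$ is elliptic in all of them by Proposition~\ref{jsj}(vi). Thus $V_n$ is conjugate into a component of the window or of its complement. In the second case the claim is Theorem~\ref{windows}. In the first case the base is a pair of pants, since the nonabelian group $V_n$ contains a nonperipheral element. Each of the three boundary curves lies in $P$ or in the frontier of the window, so has bounded trace. These three traces control the representation, and the claim follows.

Conjugate the $\rho_m$ so that they are bounded on one of the groups $V_n$. The limit on this group is discrete and faithful~\cite{jorg}, hence nonelementary. The conjugators needed for any larger $V_{n'}$ must therefore be bounded. So the ultralimit $\rho$ of the $\rho_m$ is defined on all of $G_v$, and is discrete and faithful on each $V_{n'}$. A nonelementary subgroup of $\PSL$ is discrete if its two-generator subgroups are~\cite{jorg}. Thus $\rho$ is discrete and faithful. Edge groups are parabolic because traces converge.

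\medskip
In both cases, $(*)$ shows that the groups $\rho(G_e)$ are pairwise distinct maximal parabolic subgroups. Remove from $\Hh^3/\rho(G_v)$ the corresponding open components of the thin part. They form a locally finite family, and each is the product of a torus or an open annulus with an open interval. The result $N_v$ has the required boundary, and its interior is homeomorphic to $\Hh^3/\rho(G_v)$. If $G_e\cong\Zz^2$, then the lattices $\rho_m(G_e)$ converge to the lattice $\rho(G_e)$, so the boundary orientation is $o(v,e)$.
\end{proof}

\begin{prop}\label{unique}
The set of nonabelian vertex stabilizers of $T$ depends only on $G$.
\end{prop}

\begin{proof}
Let $T'$ come from other choices $G'_m,T'_m$. A nonabelian group fixes at most one vertex in either tree. By symmetry it suffices to show that each nonabelian $G_v$ is elliptic in $T'$. For types R and S, each $V_m$ is elliptic in $T'$, by the argument at the start of Section~\ref{tree}, and we apply Proposition~\ref{limit}(ii).

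For type I, the group $G_v$ has finite index in almost all $\pi_1\Sigma_m$, with a peripheral structure independent of $m$. The boundary groups of $\Sigma_m$ are elliptic in $T'$. Suppose that $G_v$ is not. Then none of these $\Sigma_m$ is a pair of pants, and some nonperipheral $c\in G_v$ fixes an edge of $T'$, hence of some $T'_k$. Choose such an $m$ with $G'_k\subset G_m$. A vertical annulus over a curve of $\Sigma_m$ crossing $c$ gives an abelian splitting of $G'_k$ in which $c$ is hyperbolic. This contradicts Proposition~\ref{jsj}(vi).
\end{proof}

\section{Seifert vertices}\label{seif}

We keep the notation of Section~\ref{tree}. Conditions (b) and (c) are used for the first time here.

\begin{prop}\label{seifert}
If $G$ satisfies (b) and (c), then every vertex $v$ of type S is realized by a Seifert manifold.
\end{prop}

\begin{proof}
By (b), edge groups are isomorphic to $\Zz$ or $\Zz^2$; we speak of edges of rank one or two. It is enough to find a Seifert manifold $X$ with group $G_v$ whose boundary realizes the edges of rank two, with the following property. If $v$ has an edge of rank one, then $X$ is noncompact and the stabilizer of every such edge is the fiber group. Indeed, we can then remove from the base a locally finite family of open half-planes near a proper ray, one for each orbit of edges of rank one.

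Let $\phi_m\subset V_m$ be the fiber group. We use Proposition~\ref{jsj}(iii) throughout, and statements involving $m$ hold for almost all $m$.

\medskip
\emph{Case 1: $G_v$ is cyclic.} Any two edges $e,e'$ at $v$ have the same stabilizer. This is clear if $v_m$ has valence two. Otherwise the nontrivial group $G_e\cap G_{e'}$ lies in $\phi_m$. Then so do $G_e$ and $G_{e'}$, and each of them fixes both edges. Take for $X$ an open solid torus, fibered so that this stabilizer is the fiber group.

\medskip
\emph{Case 2: $G_v$ is finitely generated and not cyclic.} Either $G_v\cong\Zz^2$, or $G_v=V_m$ by Proposition~\ref{limit}(ii). So $G_v\cap\phi_m\ne1$, and the cover $X_m$ of the piece $v_m$ with group $G_v$ is Seifert fibered. If $v_m$ has valence two, then $X_m$ realizes $v$. Assume that it does not have valence two.

For an edge $e$ of rank two, $G_v\cap\Stab(e_m)$ is the centralizer of $G_e$ in $G_v$. This does not depend on $m$, so it equals $G_e$. Also $G_e$ determines $e$. Hence distinct orbits of such edges give distinct boundary tori of $X_m$, and the number of orbits is bounded in terms of the homology of $G_v$. Let $X$ be the union of $\Int X_m$ and these tori.

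Let $e$ have rank one. We claim that $G_e=G_v\cap\phi_m$. If $G_v$ is not virtually abelian, then $\phi_m$ is its largest cyclic normal subgroup. So $\phi_m$ is independent of $m$ and lies in $G_e$ with torsion-free quotient, which proves the claim. If $G_v$ is virtually abelian, some $g\in G_v\setminus G_e$ commutes with a nontrivial element of $G_e$. That element fixes $e$ and $ge$, so $G_e\subset\phi_m$. Only finitely many cyclic normal subgroups of $G_v$ contain $G_e$. So $G_v\cap\phi_m$ is independent of $m$ and fixes $e$, which again proves the claim. In particular all edges of rank one have the same stabilizer.

It remains to see that $X$ is noncompact when such an edge exists. Suppose not. Then the piece $v_m$ misses $\bord J_m$. As $v_m$ does not have valence two, $G_v=V_m$ is not virtually abelian. The edge $e$ lies on the axis of an element of $G_m$. Pulling back $T$ to $J_m$, as in the proof of Proposition~\ref{jsj}(vi), we obtain an essential annulus whose core lies in $G_e=\phi_m$. This contradicts Proposition~\ref{jsj}(iv).

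\medskip
\emph{Case 3: $G_v$ is not finitely generated.} By (b) and Proposition~\ref{limit}(ii), we have $G_v=\bigcup V_m$, and $V_m$ is not virtually abelian. The groups $\phi_m$ are nested, and their union $\phi$ is cyclic by (b). It is the stabilizer of every edge of rank one at $v$. By Proposition~\ref{jsj}(iv), $G_v$ is the normalizer of $\phi$.

Apply (c). The free product has infinitely many nontrivial factors, hence no nontrivial cyclic normal subgroup. So the normal subgroup in (c) is $\phi$. Thus $G_v$ is the amalgam over $\phi$ of the preimages $S_1,S_2,\dots$ of the factors. Each $S_i$ is torsion-free, hence isomorphic to $\Zz$, $\Zz^2$ or the Klein bottle group. It is the group of a compact orientable Seifert manifold $Y_i$ with fiber group $\phi$: a solid torus, $T^2\times I$, or a circle bundle over a M\"obius band. Attach the $Y_i$ to $S^1\times\Rr\times[0,1]$ along a locally finite family of vertical boundary annuli. This gives a noncompact Seifert manifold with group $G_v$.

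The stabilizer of an edge of rank two is canonical by Proposition~\ref{jsj}(vi), so after conjugation it lies in some $S_i$. It is maximal abelian and self-normalizing in $G_v$, so it equals $S_i$. Then $Y_i=T^2\times I$, and distinct orbits of edges give distinct indices $i$. Keep the unused boundary torus of each such $Y_i$, and delete the rest of the boundary. Each $Y_i$ can be attached with either orientation, by reflecting the attaching annulus across its core. So we can obtain the orientations $o(v,e)$.
\end{proof}

\begin{proof}[Proof that (3) implies (2) in Theorem~\ref{charac}]
Write $G$ as an increasing union of one-ended groups $G_m=\pi_1J_m$, with $J_m$ compact, irreducible and with incompressible boundary.

Suppose first that no $J_m$ is closed. By Propositions~\ref{hyperbolic} and~\ref{seifert}, we can choose a manifold $N_v$ for each orbit of vertices of $T$. Glue their boundary components in pairs, as prescribed by the graph of groups $T/G$. The gluings of tori reverse orientation by the choice of $o(v,e)$. The gluings of annuli can be made to do so without changing the maps on $\pi_1$. The result is an orientable aspherical manifold with group $G$. The gluing surfaces are locally finite, because the boundary components of each $N_v$ are. So this manifold is geometrizable.

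Suppose now that $J_1$, say, is closed. Then all $J_m$ are closed and the indices $[G_m:G_1]$ are finite. By Perelman's theorem it suffices to bound them. If $J_1$ has a hyperbolic piece, simplicial volume gives a bound. If $G_1$ is virtually solvable, then the $G_m$ are solvable of bounded derived length. So $G$ is solvable, and polycyclic by (b) and Mal'cev's theorem.

In the remaining case $J_m$ has a Seifert piece with hyperbolic base. The index is the sum of the degrees of the pieces of $J_1$ that cover it. Each degree is the product of a fiber degree, bounded by (b), and a base degree, bounded by Euler characteristic.
\end{proof}

\section{Open manifolds}\label{open}

Let $M$ be a connected $3$-manifold, which we may take without boundary, and let $G=\pi_1M$. Call a finitely generated group \emph{indecomposable} if it is not trivial, not $\Zz$, and not a nontrivial free product. For subgroups of $G$, this means one-ended, or finite and nontrivial.

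By Kurosh's theorem, two indecomposable subgroups that meet nontrivially generate an indecomposable subgroup. So lying in a common indecomposable subgroup is an equivalence relation on indecomposable subgroups. The blocks are the unions of the classes, and distinct blocks intersect trivially.

\begin{lem}[cf.~\cite{bt}]\label{handles}
\begin{enumerate}
\item Every compact subset of $M$ lies in a compact connected submanifold $K$ obtained by attaching $1$-handles to a submanifold with $\pi_1$-injective components.
\item Every block is the group of a closed irreducible summand of $M$, or of an increasing union $W=\bigcup J_m$. In the second case each $J_m$ is as in Section~\ref{compact}, and is $\pi_1$-injectively embedded in $\Int J_{m+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider compact connected submanifolds $K$ containing the given set, together with a description of $K$ as a submanifold $C$ with $1$-handles attached. Choose one that minimizes the sum of the squares of the genera of the components of $\bord C$. Suppose that $\bord C$ has a compressing disk $D$ in $M$. We may assume that $\bord D$ misses the feet of the handles. If $D\subset C$, cut $C$ along $D$. Otherwise arrange that $D$ meets the handles in cocores, and add a neighborhood of $D$ to both $C$ and $K$. Either operation lowers the sum. So $\bord C$ is $\pi_1$-injective, and so are the components of $C$.

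(ii) Exhaust $M$ by submanifolds $K_m$ as in (i). Every indecomposable subgroup of $\pi_1K_m$ injects into $G$. Let $H$ be an indecomposable subgroup of the block. It is finitely presented~\cite{core}, so we may assume that it lifts to $\pi_1K_1$. Let $G_m$ be the conjugate of a Grushko factor of $\pi_1K_m$ that contains the image of this lift. The $G_m$ form an increasing chain in $G$. Their union is the block, because any indecomposable subgroup containing $H$ lifts compatibly for large $m$.

Cut $K_1$ along spheres and disks and cap off the spheres, so as to get an irreducible $J_1$ with incompressible boundary and group $G_1$. Suppose that $J_m$ has been obtained in this way from $K_m$. A punctured copy of $J_m$ lies in $K_{m+1}$. Cut $K_{m+1}$ along its boundary spheres and cap them off. Now $J_m$ is an irreducible submanifold with $\pi_1$-injective boundary, so the remaining spheres and disks can be chosen to miss it. This gives $J_{m+1}\supset J_m$. If some $J_m$ is closed, the sequence is eventually constant.
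\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{charac}]
Clearly (2) implies (1). Assume (1). Condition (a) holds by covering theory. The group $G$ is a block, and we may assume that $G=\pi_1W$ as in Lemma~\ref{handles}(ii), since (b) and (c) hold for closed manifolds.

(b) An abelian subgroup $A$ which is not finitely generated is a noncyclic subgroup of $\Qq$~\cite{em}. Choose $m$ with $A\cap\pi_1J_m\neq1$. In the cover of $W$ with group $A$, some component of the preimage of $J_m$ has infinite cyclic group. This group is not a free factor of $A$, so the component has an incompressible annulus in its boundary. The annulus separates, because $\operatorname{Hom}(A,\Zz)=0$, and one side has group $A$, because $A$ is abelian. Attach a $2$-handle to that side along the core of the annulus. We get a $3$-manifold whose group is an infinite torsion group. This is impossible, since a finite subgroup of a $3$-manifold group lies in a finite free factor~\cite[Chapter~9]{hempel}.

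(c) By (b) and Proposition~\ref{jsj}(iv), for large $m$ the group $S\cap\pi_1J_m$ is that of a Seifert piece $\Sigma_m$ of $J_m$, and is not virtually abelian. By~\cite{js}, the embedding $\Sigma_m\subset J_{m+1}$ is isotopic to a fiber-preserving embedding into $\Int\Sigma_{m+1}$. So the base orbifolds $O_m$ form a $\pi_1$-injective increasing sequence. The quotient of $S$ by the fiber group is the group of $O:=\bigcup O_m$. It is not finitely generated, so $\chi(O_m)\to-\infty$.

Let $A\subset S$ be canonical. For large $m$, it is elliptic in the splitting of $\pi_1J_m$ along any vertical torus of $\Sigma_m$. Its image is therefore peripheral in $O_m$ for all large $m$, and is carried by an annular end of $O$. Truncate all these ends along a locally finite family of circles. The resulting orbifold is still noncompact. So it deformation retracts onto the union of a graph containing its boundary and of small disks around its cone points. Its group is thus a free product of cyclic groups, among which are the boundary groups.
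\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
(i) An infinite block is the group of a cover of $M$, so Theorem~\ref{charac} applies. A finite block is the group of a spherical manifold by Perelman's theorem.

(ii) Given a finite subset of $G$, choose blocks $B_1,\dots,B_k$ and elements $t_1,\dots,t_r$ which generate a subgroup containing it. Do this with $k+r$ minimal, and then with $k$ maximal. Let $H_i\subset B_i$ be indecomposable subgroups, so large that $L:=\langle H_1,\dots,H_k,t_1,\dots,t_r\rangle$ contains the subset. Let $L=A_1*\dots*A_s$ be a Grushko decomposition, with each $A_j$ indecomposable or infinite cyclic. By minimality $s\ge k+r$.

Each $H_i$ is conjugate into a factor. The relative form of Grushko's theorem~\cite{stallings} then gives a decomposition
\[
H_1*\dots*H_k*F_r=\Gamma_1*\dots*\Gamma_s
\]
in which $\Gamma_j$ maps onto $A_j$. It follows that $s=k+r$, and that each $\Gamma_j$ is infinite cyclic or conjugate to some $H_i$. The $k$ factors of the second kind map isomorphically. By maximality of $k$ the other $A_j$ are infinite cyclic, so the other factors do too. Thus $L=H_1*\dots*H_k*F_r$. Letting the $H_i$ exhaust the $B_i$ gives the result.
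\end{proof}

\begin{proof}[Proof of Corollary~\ref{endirr}]
Let $(J_m)$ be the given exhaustion. The group $\pi_1W$ is locally one-ended, so Theorem~\ref{charac} gives an aspherical geometrizable $N$ and a homotopy equivalence $f:W\to N$. Let $\mathcal A$ be the union of the splitting surfaces of $N$.

Deform $f$ so that $f^{-1}(\mathcal A)$ meets each $\bord J_m$ in essential curves. Then deform it in $J_1$ and in each $J_{m+1}\setminus\Int J_m$, relative to the boundary, so that the preimage there is incompressible and contains no sphere. Its components in these compact manifolds are annuli and tori. So $f^{-1}(\mathcal A)$ is a locally finite family of tori and open annuli, each containing a loop which is essential in $W$.

A compressible torus in this family bounds a solid torus. That solid torus lies in a maximal one, for otherwise local finiteness would make $W$ an increasing union of solid tori. Discard all compressible tori. Filling in the maximal solid tori does not change the image in $\pi_1W$ of the group of a piece. The remaining pieces are aspherical and $\pi_1$-injective, so each is homotopy equivalent to a cover of a piece of $N$. Finally, a cover of a Seifert piece is Seifert fibered, or is a line bundle over a surface and hence hyperbolic or Seifert fibered.
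\end{proof}

\section{Examples}\label{examples}

Let $c$ be an essential simple closed curve on a closed orientable surface $\Sigma$ of genus two. Form $\pi_1\Sigma*_{\Zz}\Qq$ by identifying $c$ with $1$. This is an increasing union of one-ended groups, each the group of $\Sigma\times I$ with a solid torus attached along an annulus. It satisfies (a) but not (b), so it is not a $3$-manifold group.

The other two examples use a classical construction in the style of Kurosh. Let $A$ be a torsion-free hyperbolic group, and let $a$ generate a maximal cyclic subgroup of $A$. Define
\[
K(A):=\bigcup_n\,A*\langle t_n\rangle,\qquad t_n=a^{-1}t_{n+1}\,a\,t_{n+1}^{-1}.
\]
With $t=t_{n+1}$, the $n$th term is the subgroup $A*\langle tat^{-1}\rangle$ of $A*\langle t\rangle$. It is malnormal in the normal closure of $A$, and the quotient by this normal closure is $\Zz$. So it is closed under taking roots. Hence centralizers of nontrivial elements of $K(A)$ are cyclic. Also $A$ is a proper subgroup whose normal closure is all of $K(A)$, so it is not a free factor.

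The group $K(\Zz)$ is locally free and nonabelian, with abelianization $\Zz$, so it is not free. Thus $K(\Zz)\times\Zz$ is locally one-ended and satisfies (a) and (b), but not (c).

Lastly, let $A$ be the group of a closed hyperbolic $3$-manifold. Then $K(A)$ satisfies (a), (b), (c) and both conclusions of Theorem~\ref{structure}; its blocks are the conjugates of $A$. If it were a $3$-manifold group, Lemma~\ref{handles}(ii) would make $A$ a free factor. So Theorem~\ref{charac} does not extend to groups that are not locally one-ended.

\end{document}
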